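\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\dif{\mathrm d}
\def\e{\mathrm e}
\def\eps{\varepsilon}
\def\sA{\mathsf A}
\def\sgn{\operatorname{sgn}}
\def\rank{\operatorname{rank}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[SDEs with a jump in the diffusion coefficient]{Strong solutions of SDEs with diffusion coefficients discontinuous across a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By estimating the local time that two solutions need in order to separate, we show that Nakao's theorem fails in every dimension $d\ge2$: an elliptic SDE whose diffusion coefficient jumps across a smooth hypersurface has, in general, no strong solution. For instance, if a scalar coefficient $\sigma$ takes two different positive values on the two sides of a connected hypersurface, then $\dif X=\sigma(X)\dif W$ has a strong solution if and only if the hypersurface is a hyperplane. We also prove pathwise uniqueness for transversal jumps of rank one, with no restriction on the curvature. As applications, skew Brownian motion across a curved membrane is a strong solution, whereas the usual SDE for a two-phase divergence form operator has none.
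\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $d\ge2$ and let $W$ be an $m$-dimensional standard Brownian motion. This paper is about the stochastic differential equation (SDE)
\begin{equation}\label{sde}
\dif X_t=b(X_t)\dif t+\sigma(X_t)\dif W_t,\qquad X_0=x\in\R^d,
\end{equation}
with Borel coefficients $b:\R^d\to\R^d$ and $\sigma:\R^d\to\R^d\otimes\R^m$. A solution is \emph{strong} if it is adapted to the completed filtration of $W$. It\^o's theorem gives a unique strong solution for Lipschitz coefficients. In many models, such as diffusion in composite media, the coefficients jump across an interface instead. We first review what nondegenerate noise is known to do for irregular coefficients.

\medskip

For additive noise, a jump of the drift does no harm. Veretennikov \cite{Ve} proved strong well-posedness for bounded measurable drifts, Krylov and R\"ockner \cite{KR} treated subcritical $L^q_tL^p_x$ drifts, and R\"ockner and Zhao \cite{RZ} treated critical ones. The limits of this theory were found recently. Hess-Childs and Rowan \cite{HR} constructed time-dependent drifts of any negative H\"older regularity with no strong solution, and Luo and Zhao \cite{LZ} gave such an example in a critical class.

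\medskip

For multiplicative noise, the general results ask for Sobolev regularity of $\sigma$. Building on \cite{Zh}, Xie and Zhang \cite{XZ} obtained Sobolev differentiable flows for continuous elliptic $\sigma$ with $\nabla\sigma\in L^q_{loc}$, $q>d+2$, allowing super-linear growth and a discontinuous drift. Krylov \cite{Kr} proved strong well-posedness for $\nabla\sigma\in L^d$. Boutiah and Kinzebulatov \cite{BK} obtained strong existence for form-bounded $\nabla\sigma$, and Champagnat and Jabin \cite{CJ} reached $\sigma\in H^1$ under bounds on the law of the solution. Some of these theorems allow $\sigma$ to be discontinuous at points. None allows a jump across a hypersurface, since $\nabla\sigma$ is then a singular measure.

\medskip

The one-dimensional theory suggests that such jumps should be admissible. Nakao \cite{Na} proved pathwise uniqueness when $\sigma$ is bounded below by a positive constant and has bounded variation; see Le Gall \cite{LG} for a proof by local times, and Prokaj \cite{Pr} for two driving Brownian motions. Piecewise constant coefficients with a flat interface reduce to this case; see \cite{FIKP}. Moreover, a jump across a smooth hypersurface does not affect uniqueness in law, by the results of Kim and Krylov \cite{KK} and localization. The classical elliptic equations without strong solutions have another origin: a symmetry of the equation, as in the examples of Tanaka and of Zvonkin and Krylov \cite{ZK}, or a very rough coefficient, as in Barlow's example \cite{Ba}. We know of no earlier result on strong solvability across a curved interface.

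\medskip

We show here that strong solvability across an interface is exceptional when $d\ge2$, and we identify two structures under which it holds. Our assumptions are the following.

\begin{enumerate}[\bf(H1)]
\item {\bf(Piecewise smoothness and ellipticity)} $G\subset\R^d$ is an open set with nonempty smooth boundary $\Gamma$, lying locally on one side of $\Gamma$. There are smooth functions $b^\pm,\sigma^\pm$ on $\R^d$ such that $(b,\sigma)$ equals $(b^+,\sigma^+)$ on $G$ and $(b^-,\sigma^-)$ off $G$. The matrix $\sigma\sigma^*$ is locally uniformly positive definite.
\item {\bf(Coercivity)} $2\langle x,b(x)\rangle+\|\sigma(x)\|^2\le C(1+|x|^2)$ for all $x\in\R^d$.
\end{enumerate}

Condition {\bf(H2)} only serves to exclude explosion, and it permits super-linear growth. Let $n$ be the unit normal of $\Gamma$ pointing into $G$. On $\Gamma$ we define
\[
J:=\sigma^+-\sigma^-,\qquad \nu^\pm:=(\sigma^\pm)^*n\in\R^m,\qquad g^\pm:=\nu^\pm/|\nu^\pm| .
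\]
Thus $\langle\nu^\pm,\dif W\rangle$ is the noise that moves the solution in the normal direction on either side. If $\sigma$ is a positive multiple of the identity, then $g^\pm$ is the Gauss map of $\Gamma$. The condition $\nu^+\ne\nu^-$ says that the range of $J$ is not tangent to $\Gamma$. Our main result is

\begin{theorem}\label{th1}
Assume {\bf(H1)} and {\bf(H2)}. Suppose that at some point $x_0\in\Gamma$ we have $\nu^+\neq\nu^-$, and that one of the following holds there:
\begin{enumerate}[\bf(A)]
\item $\rank J\ge2$, and the differential of $g^+$ or of $g^-$ has rank $d-1$;
\item $\rank J=d$, and the differential of $g^+$ or of $g^-$ has rank at least $2$.
\end{enumerate}
Then for every $x\in\R^d$ and $T>0$, SDE \eqref{sde} has a weak solution but no strong solution on $[0,T]$. In particular, pathwise uniqueness fails.
\end{theorem}

\begin{example}
The equation $\dif X_t=\big(1+1_{\{|X_t|>1\}}\big)\dif W_t$ in $\R^d$, $d\ge2$, has no strong solution, whatever the starting point.
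\end{example}

Our second result is an extension of Nakao's theorem to higher dimensions.

\begin{theorem}\label{th2}
Assume {\bf(H1)} and {\bf(H2)}, and that $\nu^+\ne\nu^-$ and $g^+\ne-g^-$ everywhere on $\Gamma$. Suppose that each point of $\Gamma$ has a neighbourhood in $\Gamma$ on which one of the following holds:
\begin{enumerate}[\bf(A$'$)]
\item $\rank J=1$;
\item $g^+$ and $g^-$ are constant.
\end{enumerate}
Then for every $x\in\R^d$, SDE \eqref{sde} has a strong solution and pathwise uniqueness holds.
\end{theorem}

Together the two theorems give a complete answer in several natural classes.

\begin{corollary}\label{co1}
Assume {\bf(H1)} and {\bf(H2)}, and fix any starting point.
\begin{enumerate}[\rm(i)]
\item Let $\Gamma$ be connected, $b=0$ and $\sigma^\pm=s^\pm I$ with distinct positive constants $s^\pm$. Then \eqref{sde} has a strong solution if and only if $\Gamma$ is a hyperplane.
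\item Let $d=2$, and let $\rank J=2$ and $g^+\neq-g^-$ on $\Gamma$. Then \eqref{sde} has a strong solution if and only if $g^+$ and $g^-$ are locally constant.
\item Let $m=d$, let $\overline G$ be diffeomorphic to a closed ball, and let $J$ be invertible on $\Gamma$. Then \eqref{sde} has no strong solution.
\end{enumerate}
\end{corollary}

\begin{remark}
The hypotheses of Theorem \ref{th1} concern one point of $\Gamma$, and they are stable under small smooth perturbations of $\Gamma$ and $\sigma^\pm$. When they hold, no sequence of processes adapted to $W$ converges in probability to a solution. This applies to the Euler scheme and to the solutions of mollified equations.
\end{remark}

\begin{remark}
The condition $g^+\ne-g^-$ in Theorem \ref{th2} excludes Tanaka's equation. We do not treat jumps with $\nu^+=\nu^-$. For $d\geq3$ there are also degenerate configurations that fall under neither theorem.
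\end{remark}

The results also apply to equations with a local time on $\Gamma$. Let $G$ be bounded, and let $\varphi$ be a smooth function which is positive on $G$, negative off $\overline G$, and equal to the signed distance near $\Gamma$. Let $s$ equal a constant $s^+>0$ on $G$ and a constant $s^->0$ off $G$. For a smooth vector field $\gamma$, consider
\begin{equation}\label{skew}
\dif X_t=s(X_t)\dif W_t+\gamma(X_t)\dif\Lambda_t,\qquad X_0=x,
\end{equation}
where $m=d$ and $\Lambda$ is the symmetric local time of $\varphi(X)$ at $0$. For $s\equiv1$ this is the multidimensional version of the skew Brownian motion of Harrison and Shepp \cite{HS}; see \cite{AB} for weak well-posedness with a flat membrane. The choice
\begin{equation}\label{div}
\gamma=\frac{(s^+)^2-(s^-)^2}{(s^+)^2+(s^-)^2}\,n\quad\text{on }\Gamma
\end{equation}
gives the diffusion generated by $\frac12\operatorname{div}(s^2\nabla)$, whose weak well-posedness is studied in \cite{BCMT}.

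\begin{corollary}\label{co2}
Let $G$ be a bounded smooth domain and $x\in\R^d$.
\begin{enumerate}[\rm(i)]
\item If $s^+=s^-$ and $0<|\langle\gamma,n\rangle|<1$ on $\Gamma$, then \eqref{skew} has a pathwise unique strong solution.
\item If $s^+\ne s^-$ and \eqref{div} holds, then \eqref{skew} has no strong solution.
\end{enumerate}
\end{corollary}

Here is the heuristic picture behind the proofs. Take two solutions with the same noise, at distance $\delta$ from each other. While $\Gamma$ separates them, their difference moves like a Brownian motion with covariance $JJ^*$. At other times it hardly moves. The normal component of the difference dies out quickly, which is the reason for Nakao's theorem. But if $g^+$ is not constant, the two normal coordinates are driven by slightly different Brownian motions, and every excursion from $\Gamma$ opens a new normal gap. Excursions of about $\delta^{-1/2}$ different dyadic heights contribute, so the mean gap is of order $\sqrt\delta$ rather than $\delta$. If $\rank J\ge2$, a normal gap produces a tangential gap of the same size, and we get an instability like that of $\dot\delta=\sqrt\delta$. If $\rank J=1$, the tangential gap is only quadratic in the normal one, and this exactly offsets the square root.

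Some tools are borrowed. The idea of testing measurability with two copies driven by almost identical noises is due to Tsirelson \cite{Ts}. Lemma \ref{legall} follows Le Gall \cite{LG}, and Lemma \ref{yw} uses the approximation of Yamada and Watanabe \cite{YW}. The central new estimates are Lemma \ref{band} and \eqref{root}.

Section 2 sets up the two-point motion near $\Gamma$. Theorems \ref{th1} and \ref{th2} are proved in Sections 3 and 4, and the corollaries in Section 5. The letters $C$ and $c$ denote positive constants that depend only on the coefficients and on the chart in use, and that may change from line to line.

\section{Preliminaries}

We begin with three standard facts.

\begin{lemma}\label{basic}
Under {\bf(H1)} and {\bf(H2)}, SDE \eqref{sde} has a weak solution for every $x$. Every solution spends zero time on $\Gamma$. For every nonempty relatively open $U\subset\Gamma$ and every $T>0$, every solution hits $U$ before time $T$ with positive probability.
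\end{lemma}

\begin{proof}
Weak solutions exist for bounded measurable coefficients with uniformly positive definite $\sigma\sigma^*$ \cite[Theorem 2.6.1]{Kry}. Truncation and {\bf(H2)} give the general case. The second claim follows from the occupation times formula for a local defining function of $\Gamma$. An It\^o process with bounded coefficients and uniformly positive definite covariance stays with positive probability in any uniform neighbourhood of a given continuous path with the same starting point \cite[Theorem I.8.5]{Bass}. For the last claim, localize and apply this to a path that crosses $\Gamma$ inside $U$.
\end{proof}

Fix $x_0\in\Gamma$ with $\nu^+(x_0)\ne\nu^-(x_0)$. A \emph{chart} at $x_0$ is a smooth diffeomorphism $\Psi=(\Psi^1,\dots,\Psi^d)$ from a neighbourhood of $x_0$ onto a neighbourhood of $0=\Psi(x_0)$ that takes $G$ to $\{x^1>0\}$. By It\^o's formula, $\Psi(X)$ solves locally an equation of the same type, with diffusion coefficient $\nabla\Psi\,\sigma$. So $J$ is multiplied on the left by an invertible matrix, and $\nu^\pm$ by a common positive factor. The hypotheses of both theorems are therefore unchanged.

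We keep the letters $b,\sigma,X$ for the transformed objects and work in a ball $B_r=\{|x|<r\}$. The radius $r<1$ is small and is chosen after the chart. In the chart, $\nu(x)$ and $\nu^\pm(x)$ denote the first rows of $\sigma(x)$ and $\sigma^\pm(x)$, for all $x\in B_r$.

Let $0\le\eps\le r$, and let $(W,\tilde W)$ be a $2m$-dimensional Brownian motion in a filtration $(\mathcal F_t)$. We call an adapted process $(X,Y)$ an \emph{$\eps$-pair} if $X$ solves the equation with noise $W$, $Y$ solves it with noise $\sqrt{1-\eps^2}\,W+\eps\tilde W$, and
\[
X_0=Y_0\in\{x^1=0\}\cap\overline{B_{r/2}} .
\]
Let $\tau_r$ be the first time that $X$ or $Y$ leaves $B_r$. Everything below takes place before $\tau_r$. It\^o's formula for $|X-X_0|^2+|Y-Y_0|^2$ gives, for any bounded stopping time $\tau$,
\begin{equation}\label{exit}
\P(\tau\ge\tau_r)\le C\,\E\tau .
\end{equation}

If $\dif V=B\,\dif t+N\,\dif(W,\tilde W)$, we call $B$ the \emph{drift}, $N$ the \emph{noise} and $NN^*$ the \emph{covariance} of $V$. Put
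\[
Z=X-Y,\qquad u=X^1,\qquad v=Y^1,\qquad z=u-v,\qquad \chi=1_{\{uv<0\}},
\]
and let $f$ and $\beta$ be the noise and the drift of $z$. Note that $|u|+|v|=|z|$ when $\chi=1$. Since $uv\ne0$ for almost every $t$, and the coefficients are Lipschitz on each side,
\begin{equation}\label{upper}
\text{the noise and the drift of $Z$ are bounded by } C(|Z|+\eps+\chi).
\end{equation}
When $\chi=1$,
\begin{equation}\label{opp}
\text{the covariance of $Z$ equals } J(0)J(0)^*+O(r).
\end{equation}
The first diagonal entry of $J(0)J(0)^*$ is $|\nu^+(0)-\nu^-(0)|^2$. Hence, for small $r$,
\begin{equation}\label{lower}
|f|\ge c\chi .
\end{equation}

Let $L$ and $\tilde L$ be the local times of $u$ and $v$ at $0$, so that $\dif|u|=\sgn(u)\dif u+\dif L$. For any It\^o process $V$, Tanaka's formula and the product rule give
\begin{align}
\dif(u^+V)&=\tfrac12V\dif L+1_{\{u>0\}}\dif(uV),\label{t1}\\
\dif(|u|V)&=V\dif L+\sgn(u)\,\dif(uV),\label{t2}\\
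\dif\big((uv)^-V\big)&=\tfrac12|z|V(\dif L+\dif\tilde L)-\chi\,\dif(uvV).\label{t3}
\end{align}
For \eqref{t3}, write $(uv)^-=u^+v^-+u^-v^+$, and note that $|v|=|z|$ when $u=0$ and $|u|=|z|$ when $v=0$.

The next two lemmas are used only in Section 4.

\begin{lemma}\label{legall}
Suppose that $\eps=0$, $g^+(0)\ne-g^-(0)$ and $r$ is small. For $T\le1$, $k\ge1$ and any stopping time $\tau\le T\wedge\tau_r$,
\[
\E(L_\tau+\tilde L_\tau)+\E\int_0^\tau\frac{\chi}{|z|}\dif t+\frac1k\,\E\int_0^\tau\frac{\dif t}{|u|+\e^{-2k}}\le C\sqrt T .
\]
\end{lemma}

\begin{proof}
For $\lambda\in[0,1]$ let $u_\lambda=\lambda u+(1-\lambda)v$. Its noise lies within $Cr$ of the segment joining $\nu^-(0)$ and $\nu^+(0)$. This segment misses the origin, so the noise is bounded below. By Tanaka's formula, the expected local time of $u_\lambda$ at any level is at most $C\sqrt T$. The occupation times formula now gives
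\[
\E\int_0^\tau h(u_\lambda)\dif t\le C\sqrt T\int_{-1}^1 h(y)\,\dif y,\qquad h\ge0 .
\]
This bounds the first and third terms. For the second, use Fatou's lemma and
\[
\frac{\chi}{|z|}\le\liminf_{a\downarrow0}\frac1{2a}\int_0^11_{\{|u_\lambda|\le a\}}\dif\lambda .\qedhere
\]
\end{proof}

\begin{lemma}\label{yw}
Let $(w,h)$ be a continuous planar semimartingale starting at the origin, with bounded noises $f_w,f_h$. Let $K$ be the total variation of its finite variation part, and let $Q=(w^2+h^2)^{1/2}$. For $k\ge1$ and any bounded stopping time $\tau$,
\[
\E Q_\tau\le\e^{-k}+\E K_\tau+\E\int_0^\tau I\,\dif t,\qquad
I:=1_{\{Q\ge\e^{-2k}\}}\Big(\frac{|f_w|^2+|f_h|^2}{kQ}+\frac{|hf_w-wf_h|^2}{Q^3}\Big).
\]
Moreover, $I\le 4(|f_w|^2+|f_h|^2)/(Q+\e^{-2k})$.
\end{lemma}

\begin{proof}
Choose $\phi\in C^2(\R_+)$ with $\phi=0$ on $[0,\e^{-2k}]$, $\phi'=1$ on $[\e^{-k},\infty)$ and $0\le\phi''(y)\le2/(ky)$. Then $0\le\phi'\le1$ and $\phi(y)\ge y-\e^{-k}$. The second order term in It\^o's formula for $\phi(Q)$ is
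\[
\frac{\phi''(Q)}{2Q^2}\,|wf_w+hf_h|^2+\frac{\phi'(Q)}{2Q^3}\,|hf_w-wf_h|^2\le I .
\]
The last assertion follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{th1}}

We show that an $\eps$-pair separates to a distance that does not depend on $\eps$. Exchanging the two sides of $\Gamma$ if necessary, we assume that the hypothesis concerns $g^+$. Put $q=d$ in case {\bf(A)} and $q=3$ in case {\bf(B)}.

We choose the chart as follows. Fix $\Psi^1$, and let $g$ be the unit vector in the direction of $(\sigma^+)^*\nabla\Psi^1$. It is a smooth extension of $g^+$. By assumption, some $q-1$ components of $g$ have linearly independent differentials along $\Gamma$ at $x_0$. We take these components, centred at $x_0$, as $\Psi^2,\dots,\Psi^q$, and complete them to a chart. In this chart $g=\nu^+/|\nu^+|$, and
\[
|g(X)-g(Y)|\ge|(Z^2,\dots,Z^q)| .
\]

Choose an invertible matrix $\sA$ such that $\sA J(0)J(0)^*\sA^*$ is an orthogonal projection. Its rank is at least $2$. In case {\bf(B)} the projection is the identity, and we take $\sA$ lower triangular. Define
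\[
\varrho:=\big(|\sA Z|^2+\eps^2\big)^{1/2},\qquad
\bar\varrho:=\Big(\sum_{i\le q}|(\sA Z)^i|^2+\eps^2\Big)^{1/2}.
\]
In both cases $\bar\varrho$ is comparable to $|(Z^1,\dots,Z^q)|+\eps$. In case {\bf(A)}, $\bar\varrho=\varrho$.

When $u,v>0$, the noises of $u$ and $v$ are $(\nu^+(X),0)$ and $\big(\sqrt{1-\eps^2}\,\nu^+(Y),\eps\nu^+(Y)\big)$. Let $f^\perp$ be the component of $f$ orthogonal to the noise of $u$. For small $r$ we get
\begin{equation}\label{twist}
|f^\perp|\ge c\big(|g(X)-g(Y)|+\eps\big)\ge c\bar\varrho-C|z|\qquad\text{when }u,v>0 .
\end{equation}

Now let $t_0\in(0,1]$ and $0<\eps<\eta\le r$, with $\eta$ small. The constants below do not depend on $t_0$, $\eps$ or $\eta$. Put
\[
\Xi:=|u|\varrho^{-1/4},\qquad\Theta:=\varrho^{9/16}\bar\varrho^{-1/2},\qquad
\tau:=t_0\wedge\tau_r\wedge\inf\{t:\varrho_t\ge\eta\ \text{ or }\ \Xi_t\ge1\ \text{ or }\ \Theta_t\ge1\}.
\]
We have $\varrho_0=\eps$, $\Xi_0=0$ and $\Theta_0=\eps^{1/16}$. On $[0,\tau]$,
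\begin{equation}\label{before}
\eps\le\varrho\le\eta,\qquad|u|\le\varrho^{1/4},\qquad\bar\varrho\ge\varrho^{9/8}.
\end{equation}
Since $\varrho\ge\eps$, all the stochastic integrals below have bounded integrands.

The following lemma is the heart of the proof. It says that $\varrho$ leaves a dyadic band after a very small amount of local time.

\begin{lemma}\label{band}
Let $S\le\tau$ be a stopping time, and put $\delta:=\varrho_S$ and
\[
S':=\tau\wedge\inf\{t\ge S:\varrho_t\notin(\delta/2,2\delta)\}.
\]
Writing $\E_S=\E(\,\cdot\,|\mathcal F_S)$, we have
\[
\E_S\int_S^{S'}\chi\,\dif t\le C\delta^2,\qquad\E_S(S'-S)\le C\delta^{1/2},\qquad\E_S(L_{S'}-L_S)\le C\delta^{3/8}.
\]
\end{lemma}

\begin{proof}
All integrals in $\dif t$ or $\dif L$ are over $[S,S']$, an interval of length at most $1$. On this interval, \eqref{upper} and \eqref{before} give
\[
|z|\le C\delta,\qquad|u|\le C\delta^{1/4},\qquad|f|+|\beta|\le C(\delta+\chi).
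\]
By It\^o's formula for $z^2$ and \eqref{lower},
\[
c\,\E_S\int\chi\,\dif t\le C\delta^2+C\delta\,\E_S\int(\delta+\chi)\dif t .
\]
Since $\delta\le\eta$ is small, this proves the first bound, and also
\begin{equation}\label{beta}
\E_S\int|\beta|\dif t\le C\delta .
\end{equation}
The second bound follows in the same way from It\^o's formula for $u^2$, because the noise of $u$ is bounded below. For the third bound, put
\[
k:=\delta^{-5/8},\qquad s:=\delta\e^{-k}.
\]
We estimate the local time separately on $\{|z|\ge s\}$ and on $\{|z|\le s\}$.

\medskip
\emph{Step 1.} Let $\phi(z)=\int_0^{|z|}\log(1+y/s)\dif y$, so that $\phi''(z)=1/(|z|+s)$. For $|z|\le C\delta$ we have $|\phi'|\le Ck$ and $0\le\phi\le Ck\delta$. It\^o's formula, \eqref{lower} and \eqref{beta} yield
\begin{equation}\label{s1}
\E_S\int\frac{\chi}{|z|+s}\dif t\le Ck\delta .
\end{equation}

\emph{Step 2.} Apply \eqref{t3} with $V=(z^2+s^2)^{-1/2}$. We have $0\le(uv)^-V\le|z|\le C\delta$. Where $uv<0$, the function $(u,v)\mapsto uvV$ has bounded first derivatives, and its second derivatives are bounded by $CV$. Since $V\ge c$, we obtain from \eqref{s1}
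\begin{equation}\label{s2}
\E_S\int1_{\{|z|\ge s\}}\dif L\le C\,\E_S\int|z|V\dif L\le C\delta+C\,\E_S\int\chi V\dif t\le Ck\delta=C\delta^{3/8}.
\end{equation}

\emph{Step 3.} Put $p=z/\delta$ and $R=(u^2+p^2+\e^{-2k})^{1/2}$. Then $R\le C_1$ for a constant $C_1\ge2$, and $\delta R\ge(|z|+s)/2$. As a function of $(u,p)$, $R$ is convex and $1$-Lipschitz, and $\Delta R\ge1/R$. Let $\Sigma$ be the covariance of $(u,p)$. By It\^o's formula and \eqref{beta},
\begin{equation}\label{conv}
\E_S\int\tr(\Sigma\nabla^2R)\dif t\le C ,
\end{equation}
and the integrand is nonnegative.

Suppose that $u,v>0$. Then $\Sigma$ is bounded and $\det\Sigma=|\nu^+(X)|^2|f^\perp|^2/\delta^2$. If $|z|\le c_0\delta^{9/8}$ for a small constant $c_0$, then \eqref{twist} and \eqref{before} give $|f^\perp|\ge c\delta^{9/8}$. Hence $\Sigma\ge c\delta^{1/4}I$, and $\tr(\Sigma\nabla^2R)\ge c\delta^{1/4}/R$. If instead $|z|>c_0\delta^{9/8}$, then $1/R\le C\delta^{-1/8}$. So \eqref{conv} implies
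\begin{equation}\label{s3}
\E_S\int\frac{1_{\{u>0,\,v>0\}}}{R}\dif t\le C\delta^{-1/4}.
\end{equation}

\emph{Step 4.} Apply \eqref{t1} with $V=\log(C_1/R)\ge0$. For $u>0$, the function $H(u,p)=u\log(C_1/R)$ satisfies
\[
0\le H\le C,\qquad|\partial_uH|+|\nabla^2H|\le\frac CR,\qquad|\partial_pH|\le1,\qquad|\partial_p^2H|\le\frac{Cu}{R^2}.
\]
When $u,v>0$, the matrix $\Sigma$ is bounded. When $u>0>v$, we have $u\le|z|\le\delta R$, and
\[
\Sigma_{11}\le C,\qquad|\Sigma_{12}|\le C/\delta,\qquad\Sigma_{22}\le C/\delta^2 .
\]
Therefore, on $\{u>0\}$, the drift of $H(u,p)$ is bounded in absolute value by
\[
C\Big(\frac{1_{\{v>0\}}}{R}+\frac{\chi}{\delta R}+\frac{|\beta|}{\delta}\Big).
\]
By \eqref{s3}, \eqref{s1} and \eqref{beta}, it follows that $\E_S\int\log(C_1/R)\dif L\le C\delta^{-1/4}$. If $u=0$ and $|z|\le s$, then $R\le\sqrt2\,\e^{-k}$, so $\log(C_1/R)\ge k$. Thus
\[
\E_S\int1_{\{|z|\le s\}}\dif L\le C\delta^{-1/4}/k=C\delta^{3/8}.
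\]
Together with \eqref{s2}, this proves the lemma.
\end{proof}

Next we sum over the bands. This is where the condition $\rank J\ge2$ enters.

\begin{lemma}\label{sum}
If $r$ is small enough, then
\[
\E\int_0^\tau\Big(\varrho^{-1/4}\,(\dif t+\dif L)+\varrho^{-31/16}\chi\,\dif t\Big)\le C\eta^{1/16}.
\]
\end{lemma}

\begin{proof}
Let $B$ and $\Sigma$ be the drift and the covariance of $\sA Z$. For $\theta\in\R$, the drift of $\varrho^\theta$ is
\begin{equation}\label{power}
\theta\varrho^{\theta-2}\Big[\langle\sA Z,B\rangle+\tfrac12\tr\Sigma-\big(1-\tfrac\theta2\big)\frac{\langle\Sigma\sA Z,\sA Z\rangle}{\varrho^2}\Big].
\end{equation}
Take $\theta=1/32$ and $M=\varrho^{1/32}$. When $\chi=1$, \eqref{opp} shows that $\Sigma$ is within $Cr$ of a projection of rank at least $2$. The bracket is then at least $\frac1{64}-Cr$, which is positive for small $r$. When $\chi=0$, \eqref{upper} shows that the bracket is $O(\varrho^2)$. So on $[0,\tau]$ the drift of $M$ is at least $-CM\ge-C\eta^{1/32}$.

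Put $S_0=0$ and $S_{j+1}=S_j'$, in the notation of Lemma \ref{band}. Since $\varrho$ is continuous and positive, $S_j=\tau$ for all large $j$. For every $N$,
\[
\E\sum_{j<N}(M_{S_{j+1}}-M_{S_j})^2=\E(M_{S_N}^2-M_0^2)-2\sum_{j<N}\E\big[M_{S_j}(M_{S_{j+1}}-M_{S_j})\big]\le C\eta^{1/16}.
\]
If $S_{j+1}<\tau$, then $(M_{S_{j+1}}-M_{S_j})^2\ge c\varrho_{S_j}^{1/16}$. Only one index satisfies $S_j<\tau=S_{j+1}$. Hence
\[
\E\sum_j\varrho_{S_j}^{1/16}1_{\{S_j<\tau\}}\le C\eta^{1/16}.
\]
By Lemma \ref{band} with $\delta=\varrho_{S_j}$, the conditional expectation of the contribution of $[S_j,S_{j+1}]$ is at most $C(\delta^{1/4}+\delta^{1/8}+\delta^{1/16})1_{\{S_j<\tau\}}$. Summing over $j$ gives the result.
\end{proof}

\begin{proposition}\label{sep}
For every $\eps$-pair with $0<\eps<\eta$, we have $\P(\varrho_\tau=\eta)\ge1-C\eta^{1/16}/t_0$.
\end{proposition}

\begin{proof}
We rule out the other reasons for stopping. Lemma \ref{sum} gives $\E\tau\le C\eta^{1/16}$. By Markov's inequality and \eqref{exit},
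\[
\P(\tau=t_0)+\P(\tau=\tau_r)\le C\eta^{1/16}/t_0 .
\]

Next we apply \eqref{t2} with $V=\varrho^{-1/4}$. By \eqref{upper}, the drift of $u\varrho^{-1/4}$ is $O(\varrho^{-1/4})$ when $\chi=0$. It is $O(\varrho^{-5/4})$ when $\chi=1$, since then $|u|\le C\varrho$. Lemma \ref{sum} therefore gives $\E\Xi_\tau\le C\eta^{1/16}$.

It remains to show that $\E\Theta_\tau\le C\eta^{1/16}$. In case {\bf(A)} this is clear, because $\Theta=\varrho^{1/16}$. Consider case {\bf(B)}. When $\chi=0$, \eqref{upper} and \eqref{before} bound the drift of $\Theta$ by
\[
C\,\Theta\,\varrho^2/\bar\varrho^2\le C\varrho^{-1/4}.
\]
When $\chi=1$, we use \eqref{power} for the first three components of $\sA Z$, with $\theta=-1/2$. The bracket is at least $\frac32-\frac54-Cr$, so the drift of $\bar\varrho^{-1/2}$ is at most $-c\bar\varrho^{-5/2}$. By the product rule, the drift of $\Theta$ is at most
\[
\Theta\Big(-\frac c{\bar\varrho^2}+\frac C{\varrho\bar\varrho}\Big).
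\]
This is negative unless $\bar\varrho$ is comparable to $\varrho$, and in that case it is at most $C\varrho^{-31/16}$. By Lemma \ref{sum}, $\E\Theta_\tau\le\eps^{1/16}+C\eta^{1/16}$.

Thus $\P(\Xi_\tau=1)+\P(\Theta_\tau=1)\le C\eta^{1/16}$, and the proposition follows.
\end{proof}

We can now give the

\begin{proof}[Proof of Theorem \ref{th1}]
Weak existence is part of Lemma \ref{basic}. Suppose that $X$ is a strong solution on $[0,T]$, so that $X=F(W)$ for a Borel nonanticipating map $F$. Let $\tau_0$ be the minimum of $T$ and the first time that $X$ hits $\Gamma\cap\Psi^{-1}(\overline{B_{r/2}})$. By Lemma \ref{basic},
\[
p_0:=\P(\tau_0\le T/2)>0 .
\]
Take an independent Brownian motion $\tilde W$. Define $W^\eps=W$ on $[0,\tau_0]$, and
\[
\dif W^\eps=\sqrt{1-\eps^2}\,\dif W+\eps\,\dif\tilde W\quad\text{after }\tau_0 .
\]
Then $W^\eps$ is a Brownian motion in the filtration of $(W,\tilde W)$. The process $Y^\eps:=F(W^\eps)$ is adapted to this filtration, solves \eqref{sde} with noise $W^\eps$, and agrees with $X$ up to time $\tau_0$.

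By Lusin's theorem, $F$ is uniformly continuous on compact sets of Wiener measure arbitrarily close to $1$. Both $W$ and $W^\eps$ are Brownian motions, and $W^\eps\to W$ uniformly on $[0,T]$. Hence
\begin{equation}\label{stable}
\sup_{t\le T}|X_t-Y^\eps_t|\to0\quad\text{in probability as }\eps\to0 .
\end{equation}

On the other hand, conditionally on $\{\tau_0\le T/2\}$, the process $(X,Y^\eps)$ shifted by $\tau_0$ is an $\eps$-pair in the chart. Take $t_0=1\wedge(T/2)$, and fix $\eta$ so small that the lower bound in Proposition \ref{sep} exceeds $1/2$. For every $\eps<\eta/2$ we get
\[
\P\Big(\sup_{t\le T}|X_t-Y^\eps_t|\ge c\eta\Big)\ge p_0/2 .
\]
This contradicts \eqref{stable}, so there is no strong solution. By the Yamada--Watanabe theorem \cite{YW}, weak existence and pathwise uniqueness would produce one. Hence pathwise uniqueness fails.
\end{proof}

\section{Proof of Theorem \ref{th2}}

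In this section $\eps=0$. We write $\hat X=(X^2,\dots,X^d)$ and $\zeta=\hat X-\hat Y$. The theorem follows from a short time estimate.

\begin{proposition}\label{short}
Under the assumptions of Theorem \ref{th2}, every $x_0\in\Gamma$ has a chart and a radius $r$ such that, for every $0$-pair and every $T\le1$,
\[
\P\big(X_t\neq Y_t\text{ for some }t\le T\big)\le CT^{1/4}.
\]
\end{proposition}

\begin{proof}
Fix $T$, and let $\delta>0$ be sufficiently small in terms of $T$. In each of the two cases we construct a stopping time $\tau\le T\wedge\tau_r$ such that $|Z|\le2\sqrt\delta$ on $[0,\tau]$ and
\begin{equation}\label{goal}
\P(\tau<T\wedge\tau_r)\le CT^{1/4}.
\end{equation}
The proposition then follows from \eqref{exit} by letting $\delta\to0$. All integrals below are over $[0,\tau]$.

\medskip
\noindent\emph{Case} {\bf(A$'$)}. The smooth vector field $\ell=JJ^*n$ spans the range of $J$. It is transversal to $\Gamma$, because $\langle\ell,n\rangle=|\nu^+-\nu^-|^2>0$. Let $\pi$ be a local parametrization of $\Gamma$ with $\pi(0)=x_0$, and let $\Psi$ be the inverse of $(y^1,\hat y)\mapsto\pi(\hat y)+y^1\ell(\pi(\hat y))$. In this chart only the first row of $J$ is nonzero. The other rows of $\sigma$ are therefore Lipschitz, and
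\begin{equation}\label{tang}
\text{the noise of $\zeta$ is bounded by } C|Z|.
\end{equation}
Let $\tau$ be the minimum of $T\wedge\tau_r$ and the first time that one of the four processes
\begin{equation}\label{four}
\frac{z^2}{\delta},\qquad\frac{|uz|}{\delta},\qquad\frac1{\delta^2}\int_0^tz^2\dif t',\qquad\frac{|\zeta|}{\delta}
\end{equation}
reaches $1$. To prove \eqref{goal}, it suffices to show that each of them has expectation at most $CT^{1/4}$ at time $\tau$. Put $\kappa:=|z|+\delta+\chi$. By \eqref{upper}, the noise and the drift of $Z$ are bounded by $C\kappa$.

\medskip
\emph{Step 1.} We claim that
\begin{equation}\label{root}
\E|z_\tau|\le C\sqrt{\delta T}.
\end{equation}
Apply Lemma \ref{yw} with $w=z$, $h=\delta u$ and $k=\delta^{-1/2}$. When $\chi=0$, we have $|f_w|+|f_h|\le C(|z|+\delta)$, and so
\[
I\le C\,\frac{z^2+\delta^2}{Q+\e^{-2k}}\le C\sqrt\delta+\frac{C\delta}{|u|+\e^{-2k}} .
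\]
When $\chi=1$, we have $|u|\le|z|$ and $|hf_w-wf_h|\le C\delta|z|$, and so
\[
I\le C\,\frac{k^{-1}+\delta^2}{|z|} .
\]
The drift of $(w,h)$ is bounded by $C\kappa\le C\sqrt\delta\,(1+\chi/|z|)$. Lemma \ref{legall} now gives
\[
\E|z_\tau|\le\e^{-k}+C\sqrt T\big(\sqrt\delta+k\delta+k^{-1}\big),
\]
which proves \eqref{root}. Since $|z_\tau|\le\sqrt\delta$, it follows that $\E z_\tau^2\le C\delta\sqrt T$.

\medskip
\emph{Step 2.} By the definition of $\tau$, we have $\int|z|\dif t\le\delta\sqrt T$. By It\^o's formula for $z^2$ and \eqref{lower},
\[
c\,\E\int\chi\,\dif t\le\E z_\tau^2+C\sqrt\delta\;\E\int\kappa\,\dif t .
\]
Absorbing the term with $\chi$ on the right, we get
\begin{equation}\label{kappa}
\E\int\kappa\,\dif t\le C\delta\sqrt T .
\end{equation}
Now use \eqref{t3} with $V=1$. Since $(uv)^-\le z^2$, we obtain
\begin{equation}\label{zL}
\E\int|z|\dif L\le C\,\E z_\tau^2+C\,\E\int\chi\,\dif t\le C\delta\sqrt T .
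\end{equation}

\emph{Step 3.} Apply \eqref{t2} with $V=(z^2+\delta^2)^{1/2}$. The drift of $uV$ is bounded by
\[
C\kappa+C|u|\,\delta^2V^{-3}|f|^2 .
\]
The second term is at most $C\delta$ when $\chi=0$, because then $|f|\le CV$. It is at most $C$ when $\chi=1$, because then $|u|\le V$. So the drift is $O(\kappa)$. By \eqref{kappa}, \eqref{zL} and Lemma \ref{legall},
\begin{equation}\label{uz}
\E|u_\tau z_\tau|\le\E\int(|z|+\delta)\dif L+C\,\E\int\kappa\,\dif t\le C\delta\sqrt T .
\end{equation}

\emph{Step 4.} The process $N=uz$ satisfies $|N|\le\delta$. Its drift is $O(\kappa)$, and its noise is $f_N=z\nu(X)+uf$. We have
\[
u^2|f|^2\le C(N^2+\delta^2+z^2\chi)\le C\delta\kappa ,
\]
and hence $z^2\le C|f_N|^2+C\delta\kappa$. It\^o's formula for $N^2$, together with \eqref{kappa} and \eqref{uz}, gives
\[
\E\int z^2\dif t\le C\,\E N_\tau^2+C\delta\,\E\int\kappa\,\dif t\le C\delta^2\sqrt T .
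\]
Finally, by \eqref{tang},
\[
\E|\zeta_\tau|\le C\Big(\E\int(z^2+\delta^2)\dif t\Big)^{1/2}+C\,\E\int\kappa\,\dif t\le C\delta T^{1/4}.
\]
All four processes in \eqref{four} have now been estimated, and \eqref{goal} follows.

\medskip
\noindent\emph{Case} {\bf(B$'$)}. Take any chart, and let $\tau=T\wedge\tau_r\wedge\inf\{t:|Z_t|\ge\delta\}$. Since $\chi\le\delta\chi/|z|$, Lemma \ref{legall} gives
\begin{equation}\label{chi}
\E\int\chi\,\dif t\le C\delta\sqrt T .
\end{equation}
By assumption, $\nu^\pm(x)=\lambda^\pm(\hat x)g^\pm+x^1\psi^\pm(x)$. Here $g^\pm$ are constant vectors, and $\lambda^\pm>0$ and $\psi^\pm$ are smooth. Put
\[
\mu^\pm:=\lambda^\pm(\hat X)/\lambda^\pm(\hat Y),\qquad w:=z-(\mu^+-1)v^++(\mu^--1)v^-,\qquad h:=\delta v^2 .
\]
The process $\log\mu^\pm=\log\lambda^\pm(\hat X)-\log\lambda^\pm(\hat Y)$ is $O(\delta)$. As in \eqref{upper}, its noise and its drift are $O(\delta+\chi)$. The same then holds for $\mu^\pm-1$. Consequently $|w-z|\le C\delta|v|$, and by Tanaka's formula the total variation in Lemma \ref{yw} satisfies
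\[
\E K_\tau\le C\,\E\int(\delta+\chi)\dif t+C\delta\,\E\tilde L_\tau\le C\delta\sqrt T .
\]

When $\chi=0$, choose the sign $\pm$ to be that of $u$ and $v$. Then $w=u-\mu^\pm v$, and
\[
f_w=\nu^\pm(X)-\mu^\pm\nu^\pm(Y)+O(\delta|v|)=u\psi^\pm(X)-\mu^\pm v\psi^\pm(Y)+O(\delta|v|).
\]
So $|f_w|+|f_h|\le C(|w|+\delta|v|)$, and $I\le C(w^2+\delta^2v^2)/Q\le C\delta$.

When $\chi=1$, we have $|v|\le|z|$ and $|z|/2\le|w|\le2|z|$. Hence $|hf_w-wf_h|\le C\delta z^2$, and $I\le C/(k|z|)+C\delta$.

We apply Lemmas \ref{yw} and \ref{legall} and let $k\to\infty$. This gives $\E|w_\tau|\le C\delta\sqrt T$. Since $\E|v_\tau|\le C\sqrt T$, also $\E|z_\tau|\le C\delta\sqrt T$. It\^o's formula for $z^2$, with \eqref{lower} and \eqref{chi}, improves \eqref{chi} to
\[
\E\int\chi\,\dif t\le C\delta\,\E|z_\tau|+C\delta\,\E\int(\delta+\chi)\dif t\le C\delta^2\sqrt T .
\]
By \eqref{upper}, it follows that $\E|Z_\tau|\le C\delta T^{1/4}$, which proves \eqref{goal}.
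\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $X$ and $Y$ be two solutions with the same Brownian motion and the same starting point. Let $S=\inf\{t:X_t\ne Y_t\}$, and suppose that $\P(S<\infty)>0$. On $\{S<\infty\}$ we have $X_S=Y_S$. This point lies on $\Gamma$ almost surely, because the coefficients are locally Lipschitz off $\Gamma$.

Countably many of the sets $\Psi^{-1}(B_{r/2})$ from Proposition \ref{short} cover $\Gamma$, so $X_S$ belongs to one of them with positive probability. Conditionally on this event, $(X,Y)$ shifted by $S$ is a $0$-pair. By the definition of $S$, it separates before every time $T>0$ with probability one. This contradicts Proposition \ref{short} for small $T$.

Thus pathwise uniqueness holds. Strong existence follows from Lemma \ref{basic} and the Yamada--Watanabe theorem.
\end{proof}

\section{Proofs of Corollaries \ref{co1} and \ref{co2}}

\begin{proof}[Proof of Corollary \ref{co1}]
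(i) Here $J=(s^+-s^-)I$ and $g^\pm=n$. If $\Gamma$ is a hyperplane, then {\bf(B$'$)} holds. Suppose that it is not. If $d=2$, then {\bf(A)} holds at any point of nonzero curvature. If $d\ge3$ and the differential of $n$ has rank at least $2$ somewhere, then {\bf(B)} holds there.

In the remaining case, $\Gamma$ is a complete connected hypersurface with zero sectional curvature. By the theorem of Hartman and Nirenberg \cite{HN}, such a hypersurface is a cylinder over a plane curve. This curve is not a line. Let $\Pi:\R^d\to\R^2$ be the orthogonal projection onto its plane. If $X$ were a strong solution, then $\Pi X$ would be a strong solution of a planar equation with $\sigma^\pm=s^\pm\Pi$ and $m=d$. That equation satisfies {\bf(A)}, which is a contradiction.

(ii) Since $J$ has rank $2$, we have $\nu^+-\nu^-=J^*n\ne0$. If $g^+$ and $g^-$ are locally constant, then {\bf(B$'$)} holds. Otherwise one of them has a nonzero derivative at some point, and {\bf(A)} holds there.

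(iii) Again $\nu^+\ne\nu^-$. The matrix $\sigma^+$ is invertible on the contractible set $\overline G$, so it is homotopic to a constant through invertible matrices. Hence $g^+:\Gamma\to\mathbb S^{d-1}$ has, up to sign, the degree of the Gauss map. By Hopf's theorem this degree is, up to sign, the Euler characteristic of $\overline G$, which is $1$. So $g^+$ is onto. By Sard's theorem it has a regular point, and {\bf(A)} holds at that point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co2}]
In both cases $|\langle\gamma,n\rangle|<1$ on $\Gamma$. We remove the local time by a change of scale, as in \cite{HS}. Let $\vartheta$ be a function on $\R$ with small support, smooth off $0$, such that $|\vartheta'|\le1$ and $\vartheta(y)=|y|$ near $0$. Define
\[
\Phi(x):=x-\vartheta(\varphi(x))\gamma(x),
\]
with $\Phi(x)=x$ outside a thin neighbourhood of $\Gamma$. This map is smooth up to $\Gamma$ on each side, it fixes $\Gamma$, and its one-sided derivatives on $\Gamma$ are $I\mp\gamma n^*$. If the support of $\vartheta$ is small enough, then $\det\nabla\Phi\ge c>0$ on each side. So $\Phi$ is a local homeomorphism equal to the identity outside a compact set. It is therefore a homeomorphism of $\R^d$, and it preserves $G$.

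Let $X$ be a continuous semimartingale with $\dif X=s(X)\dif W+\dif K$, where $K$ has finite variation and is carried by $\{t:X_t\in\Gamma\}$. By the symmetric It\^o--Tanaka formula, the part of $\dif\Phi(X)$ carried by this set is $\dif K-\gamma(X)\dif\Lambda$. Hence $X$ solves \eqref{skew} if and only if $\Phi(X)$ solves an equation of the form \eqref{sde}, whose coefficients are bounded and satisfy {\bf(H1)}. Conversely, every solution of that equation arises from such an $X$. Indeed, near $\Gamma$ the map $\Phi^{-1}$ has the form $\Phi_1+|\varphi|\Phi_2$ with smooth $\Phi_1,\Phi_2$, so the It\^o--Tanaka formula applies to it as well.

On $\Gamma$, the transformed equation has
\[
\sigma^\pm=s^\pm(I\mp\gamma n^*),\qquad\nu^\pm=s^\pm(1\mp\langle\gamma,n\rangle)\,n,\qquad g^\pm=n .
\]

(i) Here $J=-2s^+\gamma n^*$ has rank one and $\nu^+\ne\nu^-$. Theorem \ref{th2} applies, with {\bf(A$'$)}.

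(ii) Here $J$ acts on the tangent space as multiplication by $s^+-s^-$, and on $n$ as multiplication by
\[
\frac{2s^+s^-(s^--s^+)}{(s^+)^2+(s^-)^2}.
\]
So $J$ is invertible. At a point of the compact hypersurface $\Gamma$ that is farthest from the origin, the differential of $n$ has rank $d-1$. Theorem \ref{th1} applies, with {\bf(A)}.
\end{proof}

\end{document}
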